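\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{question}[theorem]{Question}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\betti}{\beta_1^{(2)}}
\numberwithin{equation}{section}

\begin{document}
\title{Perfect matchings in graphings beyond hyperfiniteness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a bounded degree bipartite graphing with vanishing first $\ell^2$-Betti number and no two-ended components admits a measurable perfect matching whenever it admits a positive measurable perfect fractional matching. This extends the theorem of Bowen, Kun and Sabok from hyperfinite graphings to, for instance, all graphings of cost one. The same method characterizes the bipartite unimodular random graphs that admit a factor of iid perfect matching, with no assumption of amenability, transitivity or expansion. We also answer a question of Bowen, Kun and Sabok by constructing a $3$-regular one-ended hyperfinite bipartite graphing with no measurable edge coloring with $3$ colors.
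\end{abstract}
\maketitle

\section{Introduction}

A basic problem of measurable combinatorics is to decide which \emph{graphings}, that is, probability measure preserving (pmp) Borel graphs, admit a measurable perfect matching (see the survey \cite{KM16}). Our graphs are locally finite, and we call them \emph{bipartite} if they have no odd cycles. A \emph{perfect fractional matching} assigns numbers in $[0,1]$ to the edges so that the sum at each vertex is $1$. In a finite bipartite graph it is an average of perfect matchings. In a graphing it may be impossible to round it at all: Laczkovich \cite{Lac88} constructed a $2$-regular acyclic graphing without a measurable perfect matching, and Kun \cite{Kun} did so for every higher degree (see also \cite{KT}).

Positive results have come from two opposite sources. One is expansion in measure. It underlies the theorem of Lyons and Nazarov \cite{LN11} and its extensions \cite{CL17,BHT}, and it applies to ergodic actions of Kazhdan groups. (For matchings that cover one side of an unbalanced graph see \cite{BBW}.) The other is hyperfiniteness. Bowen, Kun and Sabok \cite{BKS} proved that a one-ended hyperfinite bipartite graphing with a positive measurable perfect fractional matching has a measurable perfect matching, and they left the general case as a problem.

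Most graphings are neither expanding nor hyperfinite. However, hyperfinite graphings and free actions of Kazhdan groups share one property: their first $\ell^2$-Betti number $\betti$ vanishes. Our main result is that this property suffices.

\begin{theorem}\label{main}
Let $G$ be a bounded degree bipartite graphing with $\betti(G)=0$ and no two-ended components. If $G$ admits an everywhere positive measurable perfect fractional matching, then it admits a measurable perfect matching.
\end{theorem}

Here $\betti(G)$ is Gaboriau's invariant of the connectedness relation \cite{Gab02}. It vanishes exactly when a.e.\ component carries no non-constant harmonic function of finite Dirichlet energy \cite{Gab05}, and it vanishes for graphings with infinite components and cost one. The assumptions on ends and on positivity are needed by \cite{Lac88} and \cite[Example 3.1]{BKS}. The assumption $\betti(G)=0$ cannot be relaxed to $\betti(G)<\varepsilon$ (Example \ref{sharp}).

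\begin{cor}\label{groups}
Let $\Gamma$ be a finitely generated group which is not virtually cyclic and satisfies $\betti(\Gamma)=0$. Every bipartite Schreier graphing of every free pmp action of $\Gamma$ admits a measurable perfect matching.
\end{cor}

Besides amenable and Kazhdan groups, this covers all products of two infinite groups and all lattices in $\mathrm{SO}(n,1)$ for $n\ge3$. Nothing is assumed about the spectrum of the action.

If independent random labels are available, then the assumption on $\betti$ can be dropped, and we obtain a characterization. The \emph{support} of a perfect fractional matching $\tau$ consists of the edges with $0<\tau<1$. Given a two-ended component of the support, direct its edges from one class of its bipartition to the other. The net amount of $\tau$ that crosses a finite cut between the two ends does not depend on the cut, up to sign and modulo $1$. We say that $\tau$ has \emph{integral flux} if this amount is an integer for every two-ended component of the support. On a unimodular random graph \cite{AL07}, we call $\tau$ \emph{invariant} if $\tau(e)$ is a measurable function of the isomorphism class of the graph rooted at $e$.

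\begin{theorem}\label{fiid}
A locally finite bipartite unimodular random graph admits a factor of iid perfect matching if and only if it admits an invariant perfect fractional matching with integral flux. In particular, a regular bipartite unimodular random graph which is a.s.\ not two-ended admits a factor of iid perfect matching.
\end{theorem}

The last statement was known in the hyperfinite case \cite{BKS} and for non-amenable quasi-transitive graphs \cite{LN11,BHT}. The proofs in \cite{LN11,BHT} need a spectral gap of the Bernoulli graphing, which a non-amenable unimodular random graph need not have. When the support of $\tau$ is nowhere hyperfinite we prove more: the factor of iid matching can be chosen to contain each edge $e$ with probability exactly $\tau(e)$ (Theorem \ref{general}). Our results also give measurable integral flows and balanced orientations (Corollary \ref{flows}). For bounded degree graphs that are not two-ended, this answers T\'oth's question \cite{Tot} on factor of iid balanced orientations.

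Finally, Bowen, Kun and Sabok asked \cite[Section 1.1]{BKS} whether their theorem can be strengthened to a measurable version of K\H{o}nig's edge coloring theorem. It cannot.

\begin{theorem}\label{konig}
There is a $3$-regular one-ended hyperfinite bipartite graphing that admits no measurable proper edge coloring with $3$ colors.
\end{theorem}

For the hyperfinite part of a graphing we use the theorem of \cite{BKS}, together with a short argument for two-ended components. The main work concerns the nowhere hyperfinite part. From \cite{BKS} we borrow two ideas: to study an extreme point of the set of fractional matchings, and to create slack by mixing it with a positive one. Their tilings are not available here, and the support of an extreme point may be a non-amenable forest, which by Kun's example need not carry any measurable circulation.

Instead, we add a barrier function to a convex functional, as in interior point methods, and maximize. At a maximum a quadratic form is non-positive on measurable circulations. We show that this inequality passes to the $\ell^2$ circulations of single components, where measurability is no longer an issue. This is the step that uses $\betti=0$ or the random labels. Non-amenability then provides an $\ell^2$ circulation violating the inequality, unless the extreme point is integral.

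\subsection{Future work}
We do not characterize all graphings with measurable perfect matchings. The following is open to us even for actions of surface groups.

\begin{question}
Does every one-ended regular bipartite graphing admit a measurable perfect matching?
\end{question}

The proof of Theorem \ref{konig} depends on a property of Latin squares of order $3$, and we do not know whether there are such examples of degree $d\geq4$.

\subsection{Organization}
Section \ref{basics} fixes the notation, and Section \ref{statements} contains the general form of our results. Section \ref{subgraphings} constructs non-amenable subgraphings, which are used in the variational argument of Section \ref{barrier}. Sections \ref{cycles} and \ref{noise} complete this argument when $\betti=0$ and in the presence of random labels, respectively. Section \ref{twoends} treats two-ended components and proves Theorem \ref{fiid}. Section \ref{colorings} proves Theorem \ref{konig}.

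\section{Notation and basics}\label{basics}

A graphing $G$ is a locally finite pmp Borel graph on a standard probability space $(V,\nu)$. Its edge set $E$ carries the measure $\mu(F)=\frac12\int\deg_F\,d\nu$. A \emph{subgraphing} is a Borel subgraph with a non-null vertex set, equipped with the restrictions of $\nu$ and $\mu$. Functions on $V$ and $E$ are measurable, and null sets of components are ignored. We use the mass transport principle freely.

By \cite[Lemma 7.3]{KM04}, the finite subsets of components have a Borel coloring with countably many colors in which intersecting sets get different colors. Hence every Borel family of such sets has a maximal disjoint Borel subfamily. Its union is non-null if the family meets a non-null set of components.

A graphing is \emph{nowhere hyperfinite} if it is not hyperfinite on any non-null union of components. Every graphing splits into a hyperfinite and a nowhere hyperfinite part, and the two-ended components lie in the former. An increasing union of hyperfinite relations is hyperfinite a.e. A bounded degree graphing is hyperfinite if and only if one can make all components finite by deleting an edge set of arbitrarily small measure. See \cite{KM04} for these facts.

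Put
\[
(A\varphi)(v)=\sum_{e\ni v}\varphi(e),\qquad (A^*u)(vw)=u(v)+u(w).
\]
A \emph{circulation} is a function $\varphi$ on edges with $A\varphi=0$. On a bipartite component this is the usual notion, once the edges are directed from one class to the other. For an integrable $f\colon V\to\mathbb N$ let
\[
P_f=\{y\colon E\to[0,1]\ :\ Ay=f\}.
\]
Its $\{0,1\}$-valued elements are the measurable \emph{perfect $f$-matchings}. The set $P_f$ is convex and closed in $L^2(\mu)$, and it is bounded since $\|y\|_2^2\le\|y\|_1=\frac12\|f\|_1$. We write $\supp y=\{e:0<y(e)<1\}$. No vertex lies on exactly one edge of $\supp y$. Integral flux is defined as in the introduction.

Let $\iota(H)$ be the infimum of $|\partial K|/|K|$ over the nonempty finite vertex sets $K$ of a graph $H$, where $\partial K$ is the edge boundary in $H$. We call $H$ \emph{uniformly non-amenable} if it has bounded degree and $\iota(H)>0$. Such a graphing is not hyperfinite. By Cheeger's inequality \cite[Chapter 6]{LP16}, a bounded degree graph is uniformly non-amenable if and only if there is a $C$ such that
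\begin{equation}\label{poincare}
\sum_v g(v)^2\le C\sum_{vw\in E(H)}(g(v)-g(w))^2
\end{equation}
for every $\ell^2$ function $g$ on every component. We need two consequences.
\begin{itemize}
\item[(N1)] Every $\ell^2$ function $g$ on $V(H)$ equals $A\theta$ for some $\theta$ on $E(H)$ with $\|\theta\|^2\le C\|g\|^2$. Indeed, \eqref{poincare} applied to $|u|$ gives $\|u\|^2\le C\|A^*u\|^2$.
\item[(N2)] If $H'\supseteq H$ has bounded degree and all its vertices are within bounded $H'$-distance of $V(H)$, then $H'$ is uniformly non-amenable. This follows from \eqref{poincare} by summing along shortest paths to $V(H)$.
\end{itemize}

Suppose $G$ is bipartite of bounded degree. On each component let $\cK$ be the space of $\ell^2$ circulations, and $\cZ$ the closure of the finitely supported ones. Then $\cK\ominus\cZ$ consists of the gradients of harmonic functions of finite energy. Thus Gaboriau's theorem \cite[Theorem 0.3]{Gab05} reads
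\begin{equation}\label{gaboriau}
\betti(G)=0\quad\Longleftrightarrow\quad\cK=\cZ\text{ on a.e.\ component.}
\end{equation}
Consider the measurable, uniformly bounded assignments $S$ of an operator on $\ell^2$ of the edges to each component. They form a von Neumann algebra with the finite faithful trace $\Tr S=\int S(e,e)\,d\mu$. The \emph{dimension} of a measurable field $\mathcal V$ of closed subspaces is the trace of its projection. By polar decomposition, $\dim\overline{S\mathcal V}=\dim\mathcal V$ when $S$ is injective.

The \emph{Bernoulli extension} $\widetilde G$ of $G$ has as vertices the pairs $(v,\omega)$, where $\omega$ assigns iid uniform labels in $[0,1]$ to the vertices of the component of $v$. Its edges join $(v,\omega)$ to $(w,\omega)$ for $vw\in E$. We write $\E$ for integration over the labels. Splitting the vertex labels, we also obtain iid labels on the edges.

Finally, we use Stegall's variational principle (\cite{Ste78}, see also \cite[Chapter 5]{Phe93}). A maximum is \emph{strong} if every maximizing sequence converges to it in norm.

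\begin{theorem}[Stegall]\label{stegall}
Let $\cP$ be a closed bounded convex set in a Hilbert space. Let $\mathcal F\colon\cP\to[-\infty,\infty)$ be upper semicontinuous, bounded above and somewhere finite. Then there are vectors $w$ of arbitrarily small norm such that $\mathcal F+\langle w,\cdot\rangle$ has a strong maximum on $\cP$.
\end{theorem}

\section{Rounding measurable fractional matchings}\label{statements}

In the next three statements $G$ is a bipartite graphing, $f$ is integrable, and $\tau\in P_f$ satisfies $0<\tau<1$ everywhere. The first one is our main technical result.

\begin{theorem}\label{general}
Suppose that $G$ is nowhere hyperfinite.
\begin{itemize}
\item[(a)] If $G$ has bounded degree and $\betti(G)=0$, then $P_f$ is the closed convex hull of the measurable perfect $f$-matchings.
\item[(b)] The Bernoulli extension $\widetilde G$ admits a measurable perfect $f$-matching $x$ with $\E x=\tau$.
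\end{itemize}
\end{theorem}

\begin{theorem}[{Bowen--Kun--Sabok \cite[Theorem 3.3]{BKS}}]\label{bks}
If $G$ is hyperfinite and has no two-ended components, then it admits a measurable perfect $f$-matching.
\end{theorem}

\begin{prop}\label{twoended}
If $G$ is two-ended and $\tau$ has integral flux, then $G$ admits a measurable perfect $f$-matching.
\end{prop}

\begin{cor}\label{all}
Let $G$ be a bipartite graphing and let $\tau$ be any element of $P_f$ with integral flux. Then $\widetilde G$ admits a measurable perfect $f$-matching. If $\supp\tau$ has bounded degree and $\betti(\supp\tau)=0$, then so does $G$.
\end{cor}

\begin{proof}
Keep the integral values of $\tau$, delete these edges and adjust $f$. Split the remaining graphing into its nowhere hyperfinite part, its two-ended components and the rest. Apply the three statements above to the three parts.
\end{proof}

Theorem \ref{main} is the case $f=1$, since a positive $\tau$ takes the value $1$ only on components that are single edges. Corollary \ref{groups} follows by taking $\tau$ constant, as the Betti number of a free action is that of the group \cite{Gab02}.

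\begin{cor}\label{flows}
Let $G$ be a bounded degree graphing with no two-ended components, not necessarily bipartite. The following objects exist measurably on $\widetilde G$, and also on $G$ if $\betti(G)=0$.
\begin{itemize}
\item[(i)] An orientation with equal in- and out-degrees, if all degrees are even.
\item[(ii)] For each bounded real flow $\varphi$ on $G$ with integral divergence, an integral flow $\psi$ with the same divergence and $|\psi-\varphi|<2$.
\end{itemize}
\end{cor}

\begin{proof}
For (i), subdivide every edge and round $\tau=\frac12$, as in \cite{BKS}. For (ii), direct the edges in a Borel way and write $\varphi=m+2t$ with $m$ integral and $0<t\le\frac12$. Replace each edge by two parallel paths of length two, with $\tau=t$ on their first edges and $\tau=1-t$ on their second edges. Then $A\tau$ is integral. Round $\tau$, and let $\psi$ be $m$ plus the rounded values of the two first edges. Both constructions give bipartite graphings, and they preserve the ends and the absence of non-constant harmonic functions of finite energy. So Corollary \ref{all} applies.
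\end{proof}

\begin{example}\label{sharp}
Take Kun's $3$-regular acyclic measurably bipartite graphing without a measurable perfect matching \cite{Kun}. Replace each edge by a chain of $m$ copies of $K_{3,3}$ minus an edge, joined by single edges so that the result is $3$-regular and bipartite. Each copy has six vertices, so a perfect matching uses all or none of the joining edges of a chain. Hence the new graphing has no measurable perfect matching. Its components have infinitely many ends, and the old vertices have measure $1/(9m+1)$. By the compression formula \cite{Gab02}, its first $\ell^2$-Betti number is $1/(18m+2)$.
\end{example}

\section{Non-amenable subgraphings}\label{subgraphings}

The first two lemmas are versions of arguments of Kaimanovich \cite{Kai97} and of Benjamini, Lyons and Schramm \cite{BLS99}.

\begin{lemma}\label{exhaust}
Let $H$ be a bounded degree graphing and $h>0$. There are a Borel set $W\subseteq V(H)$, possibly null, with $\iota(H[W])\ge h$, and a Borel partition of $V(H)\setminus W$ into finite sets, with the following property. The edges that lie neither inside $W$ nor inside a part have measure at most $h\,\nu(V(H)\setminus W)$.
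\end{lemma}

\begin{proof}
Color the finite sets as in Section \ref{basics}, and list the colors so that each occurs infinitely often. Start with $W_0=V(H)$. Obtain $W_{i+1}$ from $W_i$ by removing every set $K\subseteq W_i$ of the $i$-th color that has fewer than $h|K|$ edges to $W_i\setminus K$. Let $W=\bigcap_i W_i$. A finite subset of $W$ has the same boundary in $W$ as in $W_i$ for all large $i$, and it was never removed. So $\iota(H[W])\ge h$. The removed sets are the parts. Charging each edge in question to an endpoint that was removed first gives the bound.
\end{proof}

\begin{lemma}\label{trim}
Let $H$ be a bounded degree graphing.
\begin{itemize}
\item[(a)] If $H$ is not hyperfinite, or if $H$ is acyclic and $\mu(E(H))>\nu(V(H))$, then it has a uniformly non-amenable subgraphing.
\item[(b)] If $\iota(H)\ge h>0$ and $D\subseteq E(H)$, then there is a Borel set $W$ such that $\nu(V(H)\setminus W)\le 4\mu(D)/h$ and $\iota((H-D)[W])\ge h/4$.
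\end{itemize}
\end{lemma}

\begin{proof}
(a) Suppose that $W$ in Lemma \ref{exhaust} is null for every $h$. Then $H$ is hyperfinite. If $H$ is acyclic, then each part spans fewer edges than vertices, so also $\mu(E(H))\le(1+h)\nu(V(H))$ for every $h$.

(b) Apply Lemma \ref{exhaust} to $H-D$ and $h/4$, and put $m=\nu(V(H)\setminus W)$. Each part $K$ has at least $h|K|$ boundary edges in $H$, and each edge bounds at most two parts. Hence $hm\le2(\mu(D)+hm/4)$.
\end{proof}

\begin{lemma}\label{core}
Let $G$ be nowhere hyperfinite, let $U\subseteq V$ be non-null and let $\rho\colon E\to(0,\infty)$. There is a uniformly non-amenable subgraphing $H$ such that $\inf_{E(H)}\rho>0$ and $\nu(U\cap V(H))>0$.
\end{lemma}

\begin{proof}
Let $G_n$ consist of the edges with $\rho\ge1/n$ whose endpoints have degree at most $n$. Let $U_n$ be the union of the $G_n$-components meeting $U$. The connectedness relations of the graphs $G_n[U_n]$ increase to that of $G$ on the saturation of $U$. So one of them is not hyperfinite, and by Lemma \ref{trim}(a) it has a uniformly non-amenable subgraphing $H_0$. For some $r$, the $r$-neighborhood of $V(H_0)$ in $G_n$ meets $U$ in a non-null set. By (N2), the subgraph of $G_n$ induced on this neighborhood is as required.
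\end{proof}

It follows that $\widetilde G$ is nowhere hyperfinite if $G$ is. Indeed, given a non-null union of components $\widetilde U$, apply the lemma to $U=\{\E1_{\widetilde U}>0\}$ and lift $H$ to $\widetilde U$.

The last lemma says that a flow along a long path can be started and stopped at little cost by letting it leak into a non-amenable graph.

\begin{lemma}\label{leak}
Let $F$ be a subgraph of $G$ of bounded degree that satisfies \eqref{poincare}, and let $\pi$ be a path in $G$ through at least $3k$ vertices of $F$. There is a circulation $s+\theta$ such that $s$ is supported on $\pi$, $\theta$ is supported on $F$, and
\[
\|s\|^2\ge k,\qquad\|\theta\|^2\le 2C/k.
\]
\end{lemma}

\begin{proof}
Let $u_1,\dots,u_{3k}$ be vertices of $F$ in their order along $\pi$. Let $|s|$ start at $0$, increase by $1/k$ at each of $u_1,\dots,u_k$, and decrease by $1/k$ at each of $u_{2k+1},\dots,u_{3k}$. Let the signs of $s$ alternate along $\pi$. Then $|s|=1$ on at least $k$ edges. The function $As$ is $\pm1/k$ at $2k$ vertices of $F$ and zero elsewhere. Use (N1) to solve $A\theta=-As$.
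\end{proof}

\section{Maximizing with a barrier}\label{barrier}

In this section $G$, $f$ and $\tau$ are as in Theorem \ref{general}. Let $\cP\subseteq P_f$ be a closed convex set containing $\tau$. Fix $w\in L^2(\mu)$ such that
\[
J(y)=\|y\|_2^2+\langle w,y\rangle
\]
has a strong maximum on $\cP$, at a point $x$. By Theorem \ref{stegall}, the set of such $w$ is dense. Since $J$ is strictly convex, $x$ is an extreme point of $\cP$. Put $T=\supp x$. Our aim is to show that $T$ is null.

Let $\rho=\tau^2(1-\tau)^2$ and define the barrier
\[
B(y)=\int\frac{\rho}{y(1-y)}\,d\mu\in(0,\infty].
\]
Below, $\eta$ runs through a sequence tending to $0$, and implied constants do not depend on $\eta$.

\begin{lemma}\label{secondorder}
There are $y=y_\eta\in\cP$ with $0<y<1$ a.e.\ such that
\begin{equation}\label{estimates}
\|y-x\|_2\to0,\qquad\int_{E\setminus T}|y-x|\,d\mu=O(\eta),\qquad B(y)=O(1/\eta),
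\end{equation}
and such that the following holds with
\[
R=\eta^2\rho\,\bigl(y^{-3}+(1-y)^{-3}\bigr).
\]
Let $\Phi$ be a bounded function, supported on a set of finite measure on which $y(1-y)$ is bounded away from $0$. If $y\pm t\Phi\in\cP$ for all small $t$, then
\begin{equation}\label{hessian}
\int(1-R)\Phi^2\,d\mu\le0.
\end{equation}
\end{lemma}

\begin{proof}
By Fatou's lemma, the functional
\[
\mathcal F(y)=J(y)-\int_{E\setminus T}|y-x|\,d\mu-\eta^2B(y)
\]
is upper semicontinuous on $\cP$. Let $z=(1-\eta)x+\eta\tau$. Concavity gives $z(1-z)\ge\eta\tau(1-\tau)$, so $B(z)\le\|\tau\|_1/\eta$. Therefore $\mathcal F(z)\ge J(x)-O(\eta)$.

By Theorem \ref{stegall}, there is a $w_\eta$ of norm at most $\eta$ such that $\mathcal F+\langle w_\eta,\cdot\rangle$ attains its maximum at some $y\in\cP$. Comparing $y$ with $z$, we get
\[
\bigl(J(x)-J(y)\bigr)+\int_{E\setminus T}|y-x|\,d\mu+\eta^2B(y)=O(\eta).
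\]
All three terms are non-negative and the maximum of $J$ is strong, so \eqref{estimates} follows. As $B(y)$ is finite, $0<y<1$ a.e.

Outside $T$ we have $x\in\{0,1\}$, so $|y-x|$ is an affine function of $y$ there. Since $1/(y(1-y))=1/y+1/(1-y)$, we obtain
\[
\mathcal F(y+t\Phi)+\mathcal F(y-t\Phi)-2\mathcal F(y)=2t^2\int(1-R)\Phi^2\,d\mu+o(t^2).
\]
The left-hand side is at most $0$ by maximality.
\end{proof}

The next proposition shows that the analogue of \eqref{hessian} fails on single components.

\begin{prop}\label{key}
Suppose that $T$ is acyclic and non-null. For all small $\eta$ there is a uniformly non-amenable subgraphing $F$, on which $y(1-y)$ is bounded away from $0$, such that a non-null set of components of $F$ carry an $\ell^2$ circulation $\varphi$ with
\[
\sum_e(1-R(e))\varphi(e)^2>0.
\]
\end{prop}

\begin{proof}
Let $V(T)$ be the set of vertices covered by $T$. As $T$ has no leaves, either $\mu(T)>\nu(V(T))$ or $T$ is a disjoint union of bi-infinite lines.

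\medskip
\textbf{Case 1.} Suppose $\mu(T)>\nu(V(T))$. Let $T_n$ consist of the edges with $1/n\le x\le1-1/n$ whose endpoints have degree at most $n$. Fix $n$ with $\mu(T_n)>\nu(V(T))$. For small $\eta$, the same inequality holds for the set of edges of $T_n$ with $|y-x|\le1/(2n)$. By Lemma \ref{trim}(a), this set contains a uniformly non-amenable subgraphing $F$. On $F$ we have $R\le16n^3\eta^2<1$. Every component of $F$ contains arbitrarily long paths, so by Lemma \ref{leak} it carries a nonzero $\ell^2$ circulation. Any such circulation will do.

\medskip
\textbf{Case 2.} Suppose that $T$ is a union of lines. On each line $x$ alternates between two values with sum $1$. Fix $\delta>0$ such that the union $L$ of the lines with $\delta\le x\le1-\delta$ is non-null, and put $U=V(L)$. Let $H$ be given by Lemma \ref{core} for $U$ and $\rho$. None of these objects depends on $\eta$.

We first remove the edges of $H$ on which $R$ is too large. Let
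\[
D=\{e\in E(H): y(e)(1-y(e))<\eta^{9/8}\}.
\]
Since $\rho$ is bounded below on $H$ and $B(y)=O(1/\eta)$, we have $\mu(D)=O(\eta^{1/8})$. Lemma \ref{trim}(b) gives $F_0=(H-D)[W]$ with $\nu(V(H)\setminus W)\to0$. It satisfies \eqref{poincare} with a constant $C$ independent of $\eta$. So there is a $c>0$ such that $\nu(U\cap W)\ge c\,\nu(U)$ for all small $\eta$. On the edges of $F_0$,
\begin{equation}\label{resistance}
R\le\eta^2\bigl(y(1-y)\bigr)^{-3}\le\eta^{-11/8}.
\end{equation}

Next we find long pieces of $L$ on which $y$ stays close to $x$. Put $n=\lfloor\eta^{-3/4}\rfloor$. Call a path in $L$ with $n$ vertices \emph{good} if $|y-x|\le\delta/2$ on all its edges and at least $cn/2$ of its vertices lie in $W$. Choose $v_1\in U$ according to the normalized measure, and follow its line in a uniformly random direction through $v_1,\dots,v_n$. By mass transport every $v_i$ has the same law as $v_1$. Write $e_i=v_iv_{i+1}$ and
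\[
\ell(v)=\sum_{e\ni v,\ e\notin T}|y-x|(e).
\]
Since $y-x$ is a circulation,
\[
\max_i|y-x|(e_i)\le|y-x|(e_1)+\sum_{i=1}^n\ell(v_i).
\]
By \eqref{estimates}, the right-hand side has expectation $o(1)+O(n\eta)=o(1)$. The proportion of the $v_i$ that lie in $W$ has expectation at least $c$, so it is at least $c/2$ with probability at least $c/2$. Hence, for small $\eta$, the random path is good with positive probability.

Let $F$ be the union of $F_0$ and all good paths. It is uniformly non-amenable by (N2), and $y(1-y)$ is bounded away from $0$ on it. Given a good path $\pi$, apply Lemma \ref{leak} to $F_0$ and $\pi$ with $k=\lfloor cn/6\rfloor$, and let $\varphi=s+\theta$. We may take $\theta$ to vanish outside the component of $F$ containing $\pi$. On $\pi$ we have $R\le16\delta^{-3}\eta^2\le\frac12$. Outside $\pi$ we have $\varphi=\theta$, and \eqref{resistance} holds wherever $\theta\neq0$. Thus
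\[
\sum_e(1-R(e))\varphi(e)^2\ \ge\ \frac12\Bigl(\sqrt k-\sqrt{2C/k}\Bigr)^2-\frac{2C}{k}\,\eta^{-11/8}.
\]
The first term has order $\eta^{-3/4}$ and the second has order $\eta^{-5/8}$. So the sum is positive for small $\eta$.
\end{proof}

\section{Graphings with vanishing first $\ell^2$-Betti number}\label{cycles}

The weight $R$ is unbounded, so we need a weighted form of \eqref{gaboriau}.

\begin{lemma}\label{weighted}
Let $G$ be a bounded degree bipartite graphing with $\betti(G)=0$, and let $m\colon E\to[1,\infty)$. On a.e.\ component, the finitely supported circulations are dense among the circulations of finite norm $(\sum_e m(e)\varphi(e)^2)^{1/2}$.
\end{lemma}

\begin{proof}
Let $S$ be multiplication by $m^{-1/2}$, which is bounded and injective. On each component put $\cK'=\{\psi\in\ell^2:S\psi\in\cK\}$, and let $\cZ'$ be the closure of the finitely supported elements of $\cK'$. We need to show $\cZ'=\cK'$. We have $S\cK'\subseteq\cK$ and $\overline{S\cZ'}=\cZ$. So \eqref{gaboriau} gives
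\[
\dim\cK'\le\dim\cK=\dim\cZ=\dim\cZ'.
\]
As $\cZ'\subseteq\cK'$ and the trace is finite and faithful, the two spaces agree a.e.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}(a)]
Use the notation of Section \ref{barrier} with $\cP=P_f$. The set $T$ is acyclic. Otherwise there is a non-null family of disjoint cycles on which $x(1-x)$ is bounded away from $0$. These cycles are even, so we could add and subtract a small alternating function on them, while $x$ is an extreme point.

Suppose $T$ is non-null, and fix a small $\eta$. The function $R$ is bounded on the subgraphing $F$ of Proposition \ref{key}. So the circulations given there have finite norm for the weight $m=1+R$, and the form $\sum(1-R)\varphi^2$ is continuous in this norm. By Lemma \ref{weighted}, a non-null set of components of $G$ carry a finitely supported circulation $\varphi$ with $\sum(1-R)\varphi^2>0$. We may take its values to be rational.

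Choose a Borel family of such circulations with disjoint supports and non-null union. Passing to a non-null subfamily, we may assume that $|\varphi|$ and $1/(y(1-y))$ are uniformly bounded on the supports. The sum $\Phi$ of the family is a bounded measurable circulation. It satisfies $y\pm t\Phi\in P_f$ for small $t$, and $\int(1-R)\Phi^2\,d\mu>0$ by mass transport. This contradicts \eqref{hessian}. Hence $x$ is a perfect $f$-matching.

Finally, let $w_0\in L^2(\mu)$ and $N>0$. We may choose $w$ within distance $1$ of $Nw_0$, and then $\langle w_0,x\rangle\ge\sup_{P_f}\langle w_0,\cdot\rangle-O(1/N)$. By the Hahn--Banach theorem, the closed convex hull of the perfect $f$-matchings is $P_f$.
\end{proof}

\section{Circulations from random labels}\label{noise}

When $\betti>0$, finite cycles do not generate all $\ell^2$ circulations. Random labels easily turn $\ell^2$ circulations into a measurable one, but the result is Gaussian, and we have to make it bounded. The tool is a relative form of the spectral gap of Bernoulli shifts (compare \cite{LN11,BHT}).

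A square integrable function $Y$ of independent labels has the orthogonal Hoeffding decomposition $Y=\sum_SY_S$, indexed by finite sets $S$ of vertices, with $Y_\emptyset=\E Y$. For a vertex $o$ define the seminorm
\[
N_o(Y)=\Bigl(\sum_{S\ni o}\frac{\E Y_S^2}{|S|}\Bigr)^{1/2}.
\]
Then $\sum_oN_o(Y)^2=\Var Y$.

\begin{lemma}\label{gap}
Let $F$ be a graphing of bounded degree that satisfies \eqref{poincare}. Every integrable function $u$ on the vertices of $\widetilde F$ satisfies
\[
\|u-\E u\|_1\le4C\|A^*u\|_1.
\]
\end{lemma}

\begin{proof}
First let $u\in L^2$, and regard $u(v)$ as a function of the labels on the component of $v$. For an edge $vw$ we have $|N_o(u(v))-N_o(u(w))|\le N_o(A^*u(vw))$. Mass transport and \eqref{poincare}, applied to $v\mapsto N_o(u(v))$, give
\begin{align*}
\|u-\E u\|_2^2&=\int\sum_vN_o(u(v))^2\,d\nu(o)\\
&\le C\int\sum_eN_o(A^*u(e))^2\,d\nu(o)\le C\|A^*u\|_2^2.
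\end{align*}
Now let $u$ take values in $\{0,\pm1\}$. Comparing $u$ with an independent copy shows $\E|u-\E u|\le2\Var u$. Also $|A^*u|^2\le2|A^*u|$, so the lemma holds for $u$. In general, put $u_t=\sgn(u)1_{\{|u|>t\}}$. Then $u=\int_0^\infty u_t\,dt$ and $|A^*u|=\int_0^\infty|A^*u_t|\,dt$, and we integrate over $t$.
\end{proof}

\begin{lemma}\label{bounded}
Let $F$ be a uniformly non-amenable graphing and $a$ a bounded function on its edges. Suppose that a non-null set of components carry an $\ell^2$ circulation $\varphi$ with $\sum a\varphi^2>0$. Then $\widetilde F$ carries a bounded measurable circulation $\Phi$ with $\E\Phi=0$ and $\int a\Phi^2>0$.
\end{lemma}

\begin{proof}
Let $\Pi$ be the projection onto the $\ell^2$ circulations, and let $Q$ be the spectral projection of $\Pi a\Pi$ for $(0,\infty)$. Then $Q\le\Pi$, and $\Tr(QaQ)>0$ by assumption. Use the labels to put iid standard Gaussians $\xi$ on the edges, and let
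\[
\Psi(e)=\sum_{e'}Q(e,e')\xi(e').
\]
This is a circulation in $L^2(E(\widetilde F))$ with $\E\Psi=0$ and $\E\Psi(e)^2=Q(e,e)$. Hence $\int a\Psi^2=\Tr(aQ)=\Tr(QaQ)>0$.

Let $Z$ be the space of bounded circulations $\Phi$ on $\widetilde F$ with $\E\Phi=0$. It suffices to show that $\Psi$ lies in the $L^2$ closure of $Z$. So let $g\in L^2$ be orthogonal to $Z$; we show $\langle g,\Psi\rangle=0$. Replacing $g$ by $g-\E g$, we may assume $\E g=0$. Then $g$ is orthogonal to every bounded circulation $\Phi$, because $\Phi-\E\Phi\in Z$.

The bounded circulations form the annihilator of $A^*(L^1)$ in $L^\infty$. By the Hahn--Banach theorem, $A^*u_n\to g$ in $L^1$ for some $u_n\in L^1$. Since $\E g=0$, we may assume $\E u_n=0$. By Lemma \ref{gap}, the sequence $u_n$ is Cauchy in $L^1$. Thus $g=A^*u$ for some $u\in L^1$.

Let $u^M=\max(-M,\min(u,M))$. Truncation is odd and $1$-Lipschitz, so $|A^*u^M|\le|g|$. By dominated convergence,
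\[
\langle g,\Psi\rangle=\lim_{M\to\infty}\langle A^*u^M,\Psi\rangle=\lim_{M\to\infty}\langle u^M,A\Psi\rangle=0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}(b)]
We maximize over a space in which unused labels are always available. Fix an uncountable set $\Lambda$. For countable $I\subseteq\Lambda$, let $G_I$ be the extension of $G$ in which every vertex has one independent label for each element of $I$. For nonempty $I$ it is isomorphic to $\widetilde G$ over $G$. The spaces $L^2(E(G_I))$ form a directed system under the natural isometric inclusions. Their union is a Hilbert space, since every sequence lies in one of them.

Let $\cP$ be the set of those $y$ in this space that are $[0,1]$-valued and satisfy $Ay=f$ and $\E y=\tau$. It is closed, bounded and convex, and it contains $\tau$. Choose $w$, $x$ and the sequence $y_\eta$ as in Section \ref{barrier}. The proof of Lemma \ref{secondorder} applies unchanged to this $\cP$. The countably many functions chosen all live on one graphing $G_I$, which is nowhere hyperfinite, so Proposition \ref{key} applies on $G_I$. Fix $i\in\Lambda\setminus I$.

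The set $T$ is acyclic. Otherwise take disjoint cycles as in Section \ref{cycles}, and multiply their alternating functions by independent fair signs read from the labels with index $i$. The sum has mean zero, and a small multiple of it can be added to and subtracted from $x$ within $\cP$. This contradicts extremality.

Suppose $T$ is non-null, and take $F$ from Proposition \ref{key}. Apply Lemma \ref{bounded} to $F$ and $a=1-R$, using the labels with index $i$, and extend $\Phi$ by zero outside $F$. Then $y\pm t\Phi\in\cP$ for small $t$, and $\int(1-R)\Phi^2>0$. This contradicts \eqref{hessian}. So $x$ is a perfect $f$-matching on $G_I$ with $\E x=\tau$.
\end{proof}

\section{The two-ended case and factor of iid perfect matchings}\label{twoends}

\begin{proof}[Proof of Proposition \ref{twoended}]
Let $\cP$ be the set of $y\in P_f$ such that, in a.e.\ component, the circulation $y-\tau$ carries no net flow from one end to the other. This set is closed and convex. By Theorem \ref{stegall}, some $J=\|\cdot\|_2^2+\langle w,\cdot\rangle$ attains its maximum on $\cP$ at a point $x$. As before, $T=\supp x$ is acyclic. Since $G$ is hyperfinite, Lemma \ref{trim}(a) shows that $T$ has average degree at most $2$, so it is a union of lines. Suppose that $T$ is non-null.

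By \cite[Proposition 2.1]{BKS}, there is a Borel family of disjoint finite connected \emph{cutsets}, each separating the two ends, which are arranged like $\mathbb Z$ in every component. By mass transport, a line of $T$ meets no first or last cutset. So it meets all of them and runs from one end to the other. In particular, each component contains finitely many lines. A single line would make the flux of $x$ non-integral. Hence each component that meets $T$ contains at least two lines.

Pass to a non-null union of such components and to a subfamily of cutsets, still arranged like $\mathbb Z$. In this way we may assume, for some $\delta>0$, that $\delta\le x\le1-\delta$ on $T$ and $\delta\le\tau\le1-\delta$ on the edges inside the cutsets.

Let $k\ge3$. Take a maximal Borel family of disjoint blocks of $3k$ consecutive cutsets. In each block $K_1,\dots,K_{3k}$ choose subpaths $\pi,\pi'$ of two different lines that cross the block from $K_1$ to $K_{3k}$ without leaving it. Let $p_j$ and $p_j'$ be their first vertices in $K_j$. For $j\le k$ and $j^*=3k+1-j$, consider the closed walk that goes along $\pi$ from $p_j$ to $p_{j^*}$, by a path inside $K_{j^*}$ to $p'_{j^*}$, back along $\pi'$ to $p'_j$, and by a path inside $K_j$ to $p_j$. Put the alternating weights $\pm\delta/(2k)$ on these $k$ walks, with signs that agree on $\pi$. Let $\Phi$ be the sum over all walks and blocks.

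Then $\Phi$ is a circulation with no net flow between the ends. It satisfies $|\Phi|\le\delta/2+\delta/(2k)$ on $T$. Outside $T$, it is supported inside the cutsets and $|\Phi|\le\delta/(2k)$. So $z\pm\Phi\in\cP$ for $z=(1-\frac1k)x+\frac1k\tau$. Moreover, $|\Phi|\ge\delta/4$ on at least $k$ edges of each block, and fewer than $3k$ cutsets lie between consecutive blocks. By mass transport, $\|\Phi\|_2^2\ge c$ for a $c>0$ independent of $k$. Therefore
\[
\tfrac12\bigl(J(z+\Phi)+J(z-\Phi)\bigr)=J(z)+\|\Phi\|_2^2\ge J(x)-O(1/k)+c.
\]
For large $k$ this contradicts the maximality of $x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fiid}]
The unimodular random graph with iid labels is a graphing $G$, and $\widetilde G$ is again the same random graph with iid labels. So sufficiency follows from Corollary \ref{all}. For a $d$-regular graph take $\tau=1/d$.

Conversely, apply a factor of iid perfect matching to the new labels of $\widetilde G$ only. This gives a measurable perfect matching $x$ on $\widetilde G$ such that $\tau=\E x$ is invariant. Outside $\supp\tau$ we have $x=\tau$ a.s., so $x-\tau$ is a circulation on $\supp\tau$. Let $K$ be a two-ended component of $\supp\tau$, and let $Y$ be the net flow of $x-\tau$ between its ends. Up to a sign that does not depend on the new labels, $Y$ is a well-defined bounded function of these labels, and $\E Y=0$.

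If $\Var Y>0$, then the vertices $o$ that maximize $N_o(Y)$ form a nonempty finite set determined by $K$. Let every vertex of $K$ spread unit mass over this set. Then these vertices receive infinite mass, so this can happen only for a null set of $K$. Hence $Y=0$ a.s. The flux of $\tau$ through $K$ therefore equals that of $x$, which is an integer.
\end{proof}

\section{Edge colorings}\label{colorings}

Our example iterates a standard operation on $K_{3,3}$. In finite graphs this operation is known to produce cubic graphs all of whose $2$-factors are Hamiltonian cycles \cite{FJLS}.

\begin{proof}[Proof of Theorem \ref{konig}]
Give $\Omega=\{0,1\}^{\mathbb N}$ the fair coin measure. Let $\sigma$ be the shift on $\Omega$, and let $\kappa$ be the transposition $(1\,2)$ of $\{1,2,3\}$. The vertices are the pairs $(0,\omega)$ and the triples $(n,\omega,i)$, where $n\ge1$, $\omega\in\Omega$ and $i\in\{1,2,3\}$. Each copy of $\Omega$ on level $n$ has mass $2^{-n}/4$. The edges are
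\[
(0,\omega)\sim(1,\sigma\omega,i),\qquad(n,\omega,i)\sim(n+1,\sigma\omega,\kappa^{\omega_0}(i)).
\]
This is a $3$-regular graphing. It is bipartite by the parity of the level, and it is hyperfinite because the levels up to $n$ span finite components.

The pairs $(n,\omega)$, with $(n+1,\sigma\omega)$ as the parent of $(n,\omega)$, form one-ended trees. Each component of our graphing consists of three copies of such a tree glued along the leaves. Every finite set lies in the three copies of the finite subtree below some node, and the complement of these copies is connected. So the graphing is one-ended.

Suppose there is a measurable proper edge coloring with the colors $1,2,3$. For $n\ge1$ let $c_{n,\omega}(i)$ be the color of the edge from $(n,\omega,i)$ to level $n+1$. Let $c_{0,\omega}(i)$ be the color of the edge from $(0,\omega)$ to $(1,\sigma\omega,i)$. The colors at the three vertices $(n+1,\omega,i)$ are the columns of the $3\times3$ array with rows
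\[
c_{n,0\omega},\qquad c_{n,1\omega}\circ\kappa,\qquad c_{n+1,\omega},
\]
where $\kappa$ is omitted for $n=0$. Every column contains each color once. So if the first two rows are permutations, then the third is one too. As each $c_{0,\omega}$ is a permutation, induction shows that all these arrays are Latin squares.

Two rows of such a square differ by a permutation of three letters without fixed points, which is even. Writing $s_n(\omega)=\sgn c_{n,\omega}$, we get
\[
s_n(\omega)=(-1)^{\omega_0}s_{n+1}(\sigma\omega)\qquad(n\ge1).
\]
By iteration, the measurable function $s_1\colon\Omega\to\{\pm1\}$ changes sign a.e.\ whenever a single digit is changed. It is therefore orthogonal to every function of finitely many digits. Thus $s_1=0$ a.e., a contradiction.
\end{proof}

\end{document}
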